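\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Functional calculus for commuting contractions]{Functional calculus for commuting contractions and contraction semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

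\begin{document}

\begin{abstract}
We show that von Neumann's inequality for four commuting contractions on a Hilbert space does not hold with any constant. For polynomials of degree at most $N$ the best constant is bounded below by a multiple of $(\log N/\log\log N)^{1/2}$. This answers a question from the 1970s for every number of variables other than three. As a consequence, there are four commuting, exponentially stable contraction semigroups on a Hilbert space whose generators have no bounded joint $\HT^{\infty}$-calculus, and we give a lower bound for the loss of regularity. We also obtain a function in the polydisc algebra no nonzero multiple of which lies in the Schur--Agler class, and we give an application to rational approximation.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Let $-A_{1},\ldots,-A_{d}$ generate commuting, exponentially stable $C_{0}$-semigroups on a Hilbert space $X$. With each bounded holomorphic function $f$ on the product $\C_{+}^{d}$ of right half-planes one can associate a closed operator $f(A)$ (see Section \ref{functional calculus}). A basic problem of functional calculus theory is to decide when there is a constant $C\geq0$, independent of $f$, such that
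\begin{align}\label{Hinfty estimate}
\norm{f(A)}_{\La(X)}\leq C\norm{f}_{\HT^{\infty}(\C_{+}^{d})}.
\end{align}
Such an estimate converts scalar inequalities into operator inequalities. For example, it allows one to deduce the stability of a numerical scheme from its behavior on the scalar test equation.

For groups the problem is well understood. Rozendaal \cite{Rozendaal} showed that the $\HT^{\infty}$-calculus of a group generator on a Banach space with type $p$ and cotype $q$ loses at most $\frac{1}{p}-\frac{1}{q}$ derivatives. On Hilbert spaces nothing is lost, as was first proved by Boyadzhiev and deLaubenfels \cite{BdL}. It follows that \eqref{Hinfty estimate} holds if the semigroups consist of invertible operators. For $d=1$ this is contained in \cite[Section 7]{Rozendaal}, and the underlying transference argument from \cite{Haase09} is not sensitive to the value of $d$. Without invertibility, \eqref{Hinfty estimate} can fail already for $d=1$ \cite{McIntosh-Yagi}, although an arbitrarily small loss of regularity then restores it \cite{Zwart,Haase-Rozendaal}.

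The classical assumption which removes this loss is contractivity (see e.g.~\cite{Fackler}). By means of the Cayley transform, \eqref{Hinfty estimate} for contraction semigroups reduces to \emph{von Neumann's inequality}
\begin{align}\label{von Neumann}
\norm{f(T_{1},\ldots,T_{d})}\leq C\sup_{z\in\T^{d}}\abs{f(z)}
\end{align}
for polynomials $f$ and commuting Hilbert space contractions $T_{1},\ldots,T_{d}$. Let $C_{d}(N)$ be the best constant in \eqref{von Neumann} for polynomials of degree at most $N$, and set $C_{d}:=\sup_{N}C_{d}(N)$. Von Neumann \cite{vonNeumann} proved that $C_{1}=1$, and And\^{o} \cite{Ando} that $C_{2}=1$. Parrott \cite{Parrott} found three commuting contractions without a unitary dilation, and examples of Kaijser and Varopoulos \cite{Varopoulos} and of Crabb and Davie \cite{Crabb-Davie} show that $C_{3}>1$. Moreover, $C_{d}$ tends to infinity with $d$ \cite{Varopoulos}, faster than any power \cite{Dixon}.

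However, these lower bounds come from polynomials of low degree in many variables, and they leave open whether $C_{d}$ is finite for a fixed $d\geq3$. This problem goes back to the 1970s; see \cite{Dixon}, \cite[Chapter 1]{Pisier} and \cite{Hartz}. The strongest results of which we are aware point in the positive direction. Hartz \cite{Hartz} proved that \eqref{von Neumann} holds with a universal constant for homogeneous polynomials in three variables. He also obtained Besov space estimates which imply that $C_{d}(N)$ grows at most like a power of $\log N$. To our knowledge it was not known that $C_{d}=\infty$ for any $d$.

In this article we solve the problem for all $d\geq4$. The following result is proved as Theorem \ref{main theorem} and Corollary \ref{growth}.

\begin{theorem}\label{main result introduction}
Von Neumann's inequality for four commuting contractions does not hold with any constant. More precisely, there exists a $c>0$ such that
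\begin{align*}
C_{4}(N)\geq c\Big(\frac{\log N}{\log\log N}\Big)^{1/2}
\end{align*}
for all $N\geq3$. In particular, $C_{d}=\infty$ for each $d\geq4$.
\end{theorem}

Together with the upper bound from \cite{Hartz}, this shows that for $d\geq4$ the growth of $C_{d}(N)$ lies between two positive powers of $\log N$. We do not decide whether $C_{3}$ is finite. Remark \ref{three variables} explains why our construction needs a fourth variable.

Theorem \ref{main result introduction} has the following consequence for semigroups, which is proved as Theorem \ref{semigroup theorem}. The size of the loss is measured on the logarithmic scale of interpolation spaces that is used in \cite[Section 5]{Rozendaal}.

\begin{theorem}\label{semigroup result introduction}
There exist generators $-A_{1},\ldots,-A_{4}$ of commuting $C_{0}$-semigroups on a Hilbert space $X$, with $\|e^{-tA_{\nu}}\|\leq e^{-t}$ for all $t\geq0$ and all $\nu$, and an $f\in\HT^{\infty}(\C_{+}^{4})$ such that $f(A)$ is unbounded. Moreover, if $B$ is the closure of $A_{1}+\ldots+A_{4}$, then the domain of $f(A)$ does not contain $(X,D(\log B))_{\theta,1}$ for any $\theta\in(0,\frac{1}{2})$.
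\end{theorem}

Hence in several variables contractivity is not a substitute for invertibility, even on Hilbert spaces. In Corollary \ref{Agler} we obtain four commuting contractions without a dilation in the loose sense, as well as a function in the polydisc algebra of infinite Schur--Agler norm. Corollary \ref{homogeneous} shows that the theorem on homogeneous polynomials from \cite{Hartz} fails in five variables.

To prove Theorem \ref{main result introduction} we construct a Hilbert seminorm on the polynomials for which multiplication by each variable is contractive. Seminorms in which certain monomials are identified also underlie the examples in \cite{Crabb-Davie,Dixon}. We use $k^{2}$ such identifications, each of which is active on its own region of the lattice $\N_{0}^{4}$. The main new tool is a gluing principle. It says that the cost of combining these identifications is not their number, but the largest number of regions that one increasing path can meet. In our example this is at most $4k$. On the other hand, we find $k^{2}$ polynomials whose moduli add up to at most one, and each of which is large on its own region.

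The idea of using disjoint events which no single path can inspect was suggested by the separation of partitions from decision trees in query complexity \cite{GPW}. Cutting out a small set by an analytic factor with geometric mean close to one is a standard device in function theory. The proof of Theorem \ref{main result introduction} does not rely on any of the results quoted above.

The article is arranged as follows. Section \ref{preliminaries} recalls the joint calculus and constructs two auxiliary polynomials. The gluing principle is established in Section \ref{gluing principle}, and in Section \ref{results for contractions} we use it to prove Theorem \ref{main result introduction} and its corollaries. Section \ref{results for semigroups} contains the proof of Theorem \ref{semigroup result introduction}, and Section \ref{rational approximation} an application to rational approximation.

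\subsection{Notation and terminology}

All Hilbert spaces are complex, and $\La(X)$ is the algebra of bounded operators on $X$. The domain of a closed operator $B$ on $X$ is $D(B)$, with the graph norm, and $D_{B}(\theta,1):=(X,D(B))_{\theta,1}$ is the real interpolation space. We write $\T$ for the unit circle, $\mathbb{D}$ for the open unit disc, and $\N_{0}:=\{0,1,2,\ldots\}$.

The lattice $\Z^{d}$ is ordered coordinatewise and has the standard basis $e_{1},\ldots,e_{d}$. A \emph{chain} is a totally ordered subset of $\N_{0}^{d}$. A set $D\subseteq\N_{0}^{d}$ is a \emph{lower set} if $0\leq\alpha\leq\beta$ and $\beta\in D$ imply $\alpha\in D$. For $\gamma\in\Z^{d}$ and $z\in\T^{d}$ we set $z^{\gamma}:=z_{1}^{\gamma_{1}}\cdots z_{d}^{\gamma_{d}}$.

The space of polynomials $p(z)=\sum_{\alpha\in\N_{0}^{d}}p_{\alpha}z^{\alpha}$ is $\Pol_{d}$. Degree means total degree, and $\norm{p}_{\infty}:=\sup_{z\in\T^{d}}\abs{p(z)}$.

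\section{Functional calculus and peak polynomials}\label{preliminaries}

\subsection{Functional calculus}\label{functional calculus}

For background on functional calculus we refer to \cite{Haase06}. Let $-A_{1},\ldots,-A_{d}$ generate commuting $C_{0}$-semigroups on a Hilbert space such that $\|e^{-tA_{\nu}}\|\leq e^{-t}$ for all $t\geq0$ and all $\nu$. Set $h(z):=\prod_{\nu}(1+z_{\nu})^{-2}$. For $f$ in the space $\HT^{\infty}(\C_{+}^{d})$ of bounded holomorphic functions on $\C_{+}^{d}$, the integral
\begin{align*}
(hf)(A):=\frac{1}{(2\pi)^{d}}\int_{\R^{d}}(hf)(z)\prod_{\nu=1}^{d}(A_{\nu}-z_{\nu})^{-1}\,\ud y,\qquad z_{\nu}=\tfrac{1}{2}+iy_{\nu},
\end{align*}
converges absolutely, and $f(A):=h(A)^{-1}(hf)(A)$ is a closed operator.

On a finite-dimensional space this is the usual holomorphic calculus, and $f\mapsto f(A)$ is bounded. We only need orthogonal sums $A_{\nu}=\bigoplus_{k}A_{\nu}^{(k)}$ of operators on finite-dimensional spaces. In that case $h(A)$ and $(hf)(A)$ are block diagonal, so that $f(A)=\bigoplus_{k}f(A^{(k)})$ with its maximal domain.

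\subsection{Peak polynomials}

The following lemma provides a polynomial $a$ which detects the point $1\in\T$, and a polynomial $q$ which is small wherever $a$ is large. It is essential that $q$ is analytic and that $q(0)$ is close to one.

\begin{lemma}\label{peak}
Let $n\geq1$ be an integer. Then there exist $a,q\in\Pol_{1}$, with real coefficients and of degree less than $4n$, such that
\begin{align}\label{peak inequality}
\abs{a(w)}+\abs{q(w)}\leq1\qquad(w\in\T),
\end{align}
$a(1)\geq\frac{1}{2}$ and $q(0)=(1+\frac{1}{n})^{-2}$.
\end{lemma}
\begin{proof}
Let $\delta:=1/n$ and $m:=4n$, and set
\begin{align*}
a_{0}(w):=\frac{\delta^{2}}{(1+\delta-w)^{2}},\qquad q_{0}(w):=\frac{(1-w)^{2}}{(1+\delta-w)^{2}}.
\end{align*}
For $w\in\T$ one has $\abs{1+\delta-w}^{2}=\delta^{2}+(1+\delta)\abs{1-w}^{2}$, hence $\abs{a_{0}}+\abs{q_{0}}\leq1$ on $\T$. Let $a$ and $q$ be obtained from $a_{0}$ and $q_{0}$ by multiplying the $l$-th Taylor coefficient by $\max(1-l/m,0)$. This amounts to convolution with a Fej\'{e}r kernel, which is nonnegative and has mean one. Therefore \eqref{peak inequality} holds, and $q(0)=q_{0}(0)=(1+\delta)^{-2}$. Since the Taylor coefficients of $a_{0}$ are nonnegative,
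\[
a(1)\geq a_{0}(1)-\frac{a_{0}'(1)}{m}=1-\frac{2}{\delta m}=\frac{1}{2}.\qedhere
\]
\end{proof}

\section{A gluing principle}\label{gluing principle}

In this section we construct commuting contractions from combinatorial data. Let $\xi\in\Z^{d}$ have at least one positive and at least one negative entry. A \emph{$\xi$-line} is a set of the form $(\alpha+\Z\xi)\cap\N_{0}^{d}$ for $\alpha\in\N_{0}^{d}$. The $\xi$-lines are finite and partition $\N_{0}^{d}$, and the $\xi$-line through $0$ is $\{0\}$.

\begin{definition}\label{branch}
A \emph{branch} is a pair $(\xi,D)$, where $\xi$ is as above and $D\subseteq\N_{0}^{d}$ is a finite lower set which is a union of $\xi$-lines. Its \emph{core} $U$ is the union of the $\xi$-lines in $D$ that have at least two points. Its \emph{seminorm} is given by
\begin{align*}
[p]^{2}:=\sum_{\ell\subseteq U}\Big|\sum_{\alpha\in\ell}p_{\alpha}\Big|^{2}\qquad(p\in\Pol_{d}),
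\end{align*}
where $\ell$ ranges over the $\xi$-lines contained in $U$.
\end{definition}

Note that $0\notin U$. The next lemma shows that multiplication by a variable can increase this seminorm only through the monomials which enter the core.

\begin{lemma}\label{one branch}
Let $(\xi,D)$ be a branch with core $U$. Then the following assertions hold:
\begin{enumerate}
\item\label{convex} If $\alpha\leq\beta\leq\gamma$ and $\alpha,\gamma\in U$, then $\beta\in U$.
\item\label{entry} For all $p\in\Pol_{d}$ and $\nu\in\{1,\ldots,d\}$,
\begin{align*}
[z_{\nu}p]^{2}\leq[p]^{2}+\sum_{\alpha\in\N_{0}^{d}\setminus U,\ \alpha+e_{\nu}\in U}\abs{p_{\alpha}}^{2}.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{convex}, note that $\beta\in D$ because $D$ is a lower set. There is an integer $l\neq0$ with $\alpha+l\xi\geq0$. Then $\beta+l\xi\geq0$, so the line through $\beta$ has at least two points.

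For \eqref{entry}, let $\ell\subseteq U$ be a $\xi$-line and set $\ell':=(\ell-e_{\nu})\cap\N_{0}^{d}$. Then
\begin{align*}
\sum_{\beta\in\ell}(z_{\nu}p)_{\beta}=\sum_{\alpha\in\ell'}p_{\alpha}.
\end{align*}
Suppose that $\ell'$ is not empty, and let $\alpha\in\ell'$. A point $\gamma\in\N_{0}^{d}$ satisfies $\gamma+e_{\nu}\in\ell$ if and only if $\gamma-\alpha\in\Z\xi$. Hence $\ell'$ is a full $\xi$-line, and it is contained in the lower set $D$. Distinct lines $\ell$ give rise to distinct lines $\ell'$. If $\ell'$ has at least two points, then $\ell'\subseteq U$ and its contribution is one of the terms of $[p]^{2}$. Otherwise $\ell'=\{\alpha\}$ with $\alpha\notin U$ and $\alpha+e_{\nu}\in U$, and its contribution is $\abs{p_{\alpha}}^{2}$.
\end{proof}

We now compensate for the extra terms in Lemma \ref{one branch} by a single weight, which is shared by all branches.

\begin{proposition}\label{gluing}
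Let $(\xi_{s},D_{s})_{s\in S}$ be a finite family of branches in $\N_{0}^{d}$, with cores $U_{s}$ and seminorms $[\cdot]_{s}$. Let $M\geq0$ be such that each chain meets $U_{s}$ for at most $M$ indices $s\in S$. Then there exist commuting nilpotent contractions $T_{1},\ldots,T_{d}$ on a finite-dimensional Hilbert space $X$, and an $x\in X$ with $\norm{x}^{2}\leq M$, such that
\begin{align}\label{gluing inequality}
\norm{p(T)x}^{2}\geq\sum_{s\in S}[p]_{s}^{2}\qquad(p\in\Pol_{d}).
\end{align}
\end{proposition}
\begin{proof}
For $\alpha\in\N_{0}^{d}$ let
\begin{align*}
W(\alpha):=\max_{\Gamma}\#\{s\in S\mid\alpha\notin U_{s},\ \Gamma\cap U_{s}\neq\emptyset\},
\end{align*}
where $\Gamma$ ranges over the chains in $\alpha+\N_{0}^{d}$. Then $W(0)\leq M$. Since each $D_{s}$ is a lower set, $W$ vanishes outside the finite set $\bigcup_{s}D_{s}$.

For $\nu\in\{1,\ldots,d\}$ let $I_{\nu}(\alpha):=\{s\in S\mid\alpha\notin U_{s},\ \alpha+e_{\nu}\in U_{s}\}$. We claim that
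\begin{align}\label{weight inequality}
W(\alpha+e_{\nu})+\#I_{\nu}(\alpha)\leq W(\alpha).
\end{align}
Let $\Gamma$ be a chain at which the maximum in $W(\alpha+e_{\nu})$ is attained, and let $I$ be the set of indices counted by this maximum. For $s\in I$ the core $U_{s}$ contains a point above $\alpha+e_{\nu}$ but not $\alpha+e_{\nu}$ itself. Hence $\alpha\notin U_{s}$, by Lemma \ref{one branch}\eqref{convex}, and $I$ is disjoint from $I_{\nu}(\alpha)$. The chain $\Gamma\cup\{\alpha+e_{\nu}\}$ lies in $\alpha+\N_{0}^{d}$ and meets $U_{s}$ for all $s\in I\cup I_{\nu}(\alpha)$. This proves \eqref{weight inequality}.

Now define a seminorm on $\Pol_{d}$ by
\begin{align*}
\norm{p}_{*}^{2}:=\sum_{\alpha\in\N_{0}^{d}}W(\alpha)\abs{p_{\alpha}}^{2}+\sum_{s\in S}[p]_{s}^{2}.
\end{align*}
It comes from a positive semidefinite sesquilinear form. By Lemma \ref{one branch}\eqref{entry} and \eqref{weight inequality},
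\begin{align*}
\norm{z_{\nu}p}_{*}^{2}\leq\sum_{\alpha\in\N_{0}^{d}}\big(W(\alpha+e_{\nu})+\#I_{\nu}(\alpha)\big)\abs{p_{\alpha}}^{2}+\sum_{s\in S}[p]_{s}^{2}\leq\norm{p}_{*}^{2}.
\end{align*}
Let $X$ be the quotient of $\Pol_{d}$ by the null space of $\norm{\cdot}_{*}$. Multiplication by $z_{\nu}$ induces a contraction $T_{\nu}$ on $X$, and these contractions commute. All but finitely many monomials are null, so $X$ is a finite-dimensional Hilbert space and each $T_{\nu}$ is nilpotent.

Let $x$ be the class of the constant polynomial $1$. Since no core contains $0$, one has $\norm{x}^{2}=W(0)\leq M$. Finally, $p(T)x$ is the class of $p$, which yields \eqref{gluing inequality}.
\end{proof}

\section{Results for commuting contractions}\label{results for contractions}

\subsection{The main result for commuting contractions}

We now prove a quantitative form of Theorem \ref{main result introduction}.

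\begin{theorem}\label{main theorem}
Let $k\geq2$ be an integer. Then there exist commuting nilpotent contractions $T_{1},\ldots,T_{4}$ on a finite-dimensional Hilbert space, and an $f\in\Pol_{4}$ of degree at most $(24k^{4})^{k+1}$, such that
\begin{align*}
\norm{f}_{\infty}\leq1\qquad\text{and}\qquad\norm{f(T)}\geq\frac{\sqrt{k}}{30}.
\end{align*}
\end{theorem}
\begin{proof}
Set
\begin{align*}
n:=k^{2},\qquad m:=4n,\qquad L:=nm,\qquad R:=6L=24k^{4}.
\end{align*}
Let $S:=\{1,\ldots,k\}^{2}$, and write $(i',j')\prec(i,j)$ if $i'<i$, or if $i'=i$ and $j'<j$. This is a total order on $S$. For $s=(i,j)\in S$ define
\begin{align*}
t_{s}&:=(R^{i},R^{j},R^{i},R^{k-j}),\\
\xi_{s}&:=(R^{i},R^{j},-R^{i},-R^{k-j}),\\
D_{s}&:=\Big\{\alpha\in\N_{0}^{4}\,\Big|\,\sum_{\nu=1}^{4}\frac{\alpha_{\nu}}{t_{s,\nu}}\leq4L\Big\}.
\end{align*}
The linear functional which defines $D_{s}$ vanishes at $\xi_{s}$, so $(\xi_{s},D_{s})$ is a branch. Denote its core by $U_{s}$ and its seminorm by $[\cdot]_{s}$.

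\emph{Step 1: each chain meets at most $4k$ cores.} Let $s=(i,j)$ and $\alpha\in U_{s}$. Then $\alpha_{\nu}\leq4Lt_{s,\nu}<Rt_{s,\nu}$ for all $\nu$, and $\alpha+l\xi_{s}\geq0$ for some integer $l\neq0$. If $l<0$, then $\alpha_{\nu}\geq t_{s,\nu}$ for $\nu=1,2$, and therefore
\begin{align}\label{first side}
(\lfloor\log_{R}\alpha_{1}\rfloor,\lfloor\log_{R}\alpha_{2}\rfloor)=(i,j).
\end{align}
If $l>0$, then $\alpha_{\nu}\geq t_{s,\nu}$ for $\nu=3,4$, and therefore
\begin{align}\label{second side}
(\lfloor\log_{R}\alpha_{3}\rfloor,\lfloor\log_{R}\alpha_{4}\rfloor)=(i,k-j).
\end{align}
The left-hand sides of \eqref{first side} and \eqref{second side} are nondecreasing functions of $\alpha$. A subset of a $k\times k$ grid which is totally ordered coordinatewise has at most $2k-1$ elements. Hence, along a given chain, each of \eqref{first side} and \eqref{second side} can hold for at most $2k-1$ indices $s$.

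By Proposition \ref{gluing} there are commuting nilpotent contractions $T_{1},\ldots,T_{4}$ on a finite-dimensional Hilbert space, and a vector $x$, such that
\begin{align}\label{the tuple}
\norm{x}^{2}\leq4k\qquad\text{and}\qquad\norm{p(T)x}\geq[p]_{s}\quad(p\in\Pol_{4},\ s\in S).
\end{align}

\emph{Step 2: the polynomials $g_{s}$.} For $s'=(i',j')\prec s=(i,j)$ let
\begin{align*}
\eta(s',s):=\begin{cases}-\xi_{s'}&\text{if }j'\leq j,\\ \phantom{-}\xi_{s'}&\text{if }j'>j.\end{cases}
\end{align*}
In the first case the negative entries of $\eta(s',s)$ are $-R^{i'}$ and $-R^{j'}$, in positions $1$ and $2$. In the second case they are $-R^{i'}$ and $-R^{k-j'}$, in positions $3$ and $4$. Since $i'\leq i$, in both cases
\begin{align}\label{one side}
\eta(s',s)\geq-t_{s}.
\end{align}
Clearly $\xi_{s}\geq-t_{s}$ as well. Let $a$ and $q$ be the polynomials from Lemma \ref{peak}, which have degree less than $m$, and set
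\begin{align}\label{define g}
g_{s}(z):=z^{Lt_{s}}\,a(z^{\xi_{s}})\prod_{s'\prec s}q(z^{\eta(s',s)})\qquad(z\in\T^{4}).
\end{align}
Apart from $z^{Lt_{s}}$ there are at most $n$ factors in \eqref{define g}. So each exponent in $g_{s}$ is the sum of $Lt_{s}$ and at most $nm=L$ vectors, each of which is $\xi_{s}$ or some $\eta(s',s)$. By \eqref{one side} all exponents lie in $\N_{0}^{4}$, that is, $g_{s}\in\Pol_{4}$. Each of these vectors has two positive entries, both at most $R^{k}$. Hence the degree of $g_{s}$ is at most $4LR^{k}+2LR^{k}=R^{k+1}$.

\emph{Step 3: the sum of the moduli is at most one.} Fix $z\in\T^{4}$ and let $b_{s}:=\abs{a(z^{\xi_{s}})}\in[0,1]$. Since $a$ has real coefficients, also $\abs{a(z^{-\xi_{s}})}=b_{s}$. So \eqref{peak inequality} gives $\abs{q(z^{\eta(s',s)})}\leq1-b_{s'}$ for either choice of sign, and
\begin{align}\label{sum of moduli}
\sum_{s\in S}\abs{g_{s}(z)}\leq\sum_{s\in S}b_{s}\prod_{s'\prec s}(1-b_{s'})=1-\prod_{s\in S}(1-b_{s})\leq1.
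\end{align}

\emph{Step 4: each $g_{s}$ is large on its own branch.} Fix $s=(i,j)$, and let $\ell$ be the $\xi_{s}$-line through $Lt_{s}$. It is contained in $D_{s}$ and it also contains $Lt_{s}+\xi_{s}$, so $\ell\subseteq U_{s}$. We compute the sum of the coefficients of $g_{s}$ on $\ell$.

When \eqref{define g} is expanded, a term has its exponent in $\ell$ if and only if the powers $l_{s'}\in\{0,\ldots,m-1\}$ taken from the factors $q$ satisfy
\begin{align}\label{relation}
\sum_{s'\prec s}l_{s'}\,\eta(s',s)=l\xi_{s}
\end{align}
for some $l\in\Z$. We claim that this forces all $l_{s'}$ to vanish. We use that an identity $\sum_{r}c_{r}R^{r}=0$ with integers $\abs{c_{r}}<R$ implies $c_{r}=0$ for all $r$, as one sees by considering the lowest nonzero term.

The first coordinate of \eqref{relation} gives $\abs{l}R^{i}\leq\sum_{s'}l_{s'}R^{i}$, so $\abs{l}\leq L$. The second coordinate reads
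\begin{align*}
-\sum_{j'\leq j}\Big(\sum_{i'}l_{(i',j')}\Big)R^{j'}+\sum_{j'>j}\Big(\sum_{i'}l_{(i',j')}\Big)R^{j'}-lR^{j}=0,
\end{align*}
where the inner sums run over those $i'$ for which $(i',j')\prec s$. The coefficient of each power of $R$ has modulus at most $2L<R$, and so it vanishes. As the $l_{s'}$ are nonnegative, $l_{(i',j')}=0$ whenever $j'\neq j$. The remaining indices are $(i',j)$ with $i'<i$, and the first coordinate of \eqref{relation} now reads
\begin{align*}
\sum_{i'<i}l_{(i',j)}R^{i'}+lR^{i}=0.
\end{align*}
Hence these $l_{(i',j)}$ vanish too, which proves the claim.

It follows that only the constant terms of the factors $q$ contribute on $\ell$, whereas all terms of $a$ do. By Lemma \ref{peak},
\begin{align}\label{large on branch}
[g_{s}]_{s}\geq\Big|\sum_{\alpha\in\ell}(g_{s})_{\alpha}\Big|=a(1)\,q(0)^{\#\{s'\mid s'\prec s\}}\geq\frac{1}{2}\Big(1+\frac{1}{n}\Big)^{-2n}\geq\frac{1}{2e^{2}}.
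\end{align}

\emph{Step 5: conclusion.} The average of $\|\sum_{s}\varepsilon_{s}g_{s}(T)x\|^{2}$ over all $\varepsilon\in\{-1,1\}^{S}$ equals $\sum_{s}\norm{g_{s}(T)x}^{2}$. By \eqref{the tuple} and \eqref{large on branch} there is therefore a choice of signs such that $f:=\sum_{s}\varepsilon_{s}g_{s}$ satisfies
\begin{align*}
\norm{f(T)x}^{2}\geq\frac{k^{2}}{4e^{4}}.
\end{align*}
Since $\norm{x}^{2}\leq4k$, we obtain $\norm{f(T)}\geq\sqrt{k}/(4e^{2})\geq\sqrt{k}/30$. Finally, $\norm{f}_{\infty}\leq1$ by \eqref{sum of moduli}, and $f$ has degree at most $R^{k+1}$ by Step 2.
\end{proof}

\begin{remark}\label{three variables}
The gain in the proof is the ratio $\#S/M$ in Proposition \ref{gluing}, and for $d\leq3$ this ratio is bounded. Indeed, let $(\xi,D)$ be a branch with nonempty core $U$, and let $\xi_{+}$ and $\xi_{-}$ be the positive and negative parts of $\xi$. There is an $\alpha$ with $\alpha,\alpha+\xi\in U$. Then $\xi_{-}\leq\alpha$, so $\xi_{-}\in D$, and hence $\xi_{-},\xi_{+}\in U$. If $d\leq3$, then one of these two points lies on a coordinate axis. Each axis is a chain, so at most $3M$ of the cores are nonempty. In four variables both $\xi_{+}$ and $\xi_{-}$ can have two nonzero entries, and this is what Step 1 uses.
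\end{remark}

\subsection{More results for commuting contractions}

We first express the lower bound in terms of the degree. The case $d=4$ of the following corollary is Theorem \ref{main result introduction}.

\begin{corollary}\label{growth}
Let $d\geq4$. Then there exists a $c_{d}>0$ such that
\begin{align*}
C_{d}(N)\geq c_{d}\Big(\frac{\log N}{\log\log N}\Big)^{\lfloor d/4\rfloor/2}
\end{align*}
for all $N\geq3$.
\end{corollary}
\begin{proof}
Since $C_{d}(N)\geq1$, we may assume that $N$ is large. Let $r:=\lfloor d/4\rfloor$, and let $k$ be the largest integer with $r(24k^{4})^{k+1}\leq N$. Then $k\geq c\log N/\log\log N$ for some $c>0$ independent of $N$. Take $T$ and $f$ from Theorem \ref{main theorem}. Let $r$ copies of $T$ act on the different factors of the $r$-fold Hilbert space tensor product, and let the remaining $d-4r$ contractions be zero. The product of $r$ copies of $f$, in disjoint groups of variables, has degree at most $N$ and supremum norm at most one. Its value at this tuple is $f(T)^{\otimes r}$, which has norm at least $(\sqrt{k}/30)^{r}$.
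\end{proof}

The \emph{Schur--Agler class} consists of the holomorphic functions $f$ on $\mathbb{D}^{d}$ such that $\norm{f(T)}\leq1$ for all commuting $d$-tuples $T$ of strict contractions \cite{Agler}. For $d\leq2$ it is the unit ball of $\HT^{\infty}(\mathbb{D}^{d})$. The \emph{polydisc algebra} is the space of continuous functions on $\overline{\mathbb{D}}{}^{d}$ which are holomorphic on $\mathbb{D}^{d}$.

\begin{corollary}\label{Agler}
The following assertions hold:
\begin{enumerate}
\item\label{no dilation} There exist commuting contractions $T_{1},\ldots,T_{4}$ on a separable Hilbert space for which \eqref{von Neumann} holds with no constant $C$. In particular, there are no commuting unitaries $V_{1},\ldots,V_{4}$ and bounded operators $J$ and $Q$ such that $T^{\alpha}=QV^{\alpha}J$ for all $\alpha\in\N_{0}^{4}$.
\item\label{not Agler} There exists a function in the polydisc algebra on $\mathbb{D}^{4}$ no nonzero multiple of which belongs to the Schur--Agler class.
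\end{enumerate}
\end{corollary}
\begin{proof}
Let $T^{(k)}$ be the tuple from Theorem \ref{main theorem}. For \eqref{no dilation} take $T:=\bigoplus_{k}T^{(k)}$. By the spectral theorem, a representation $T^{\alpha}=QV^{\alpha}J$ would imply \eqref{von Neumann} with $C=\norm{Q}\norm{J}$.

For \eqref{not Agler}, note that $f(T^{(k)})$ involves only finitely many Taylor coefficients of $f$, because $T^{(k)}$ is nilpotent. So each map $f\mapsto f(T^{(k)})$ is bounded on the polydisc algebra, and the norms of these maps tend to infinity. The uniform boundedness principle yields an $f$ with $\sup_{k}\|f(T^{(k)})\|=\infty$. Since $f(\rho T^{(k)})\to f(T^{(k)})$ as $\rho\uparrow1$, this function is as required.
\end{proof}

\begin{corollary}\label{homogeneous}
There is no constant $C$ such that \eqref{von Neumann} holds for all homogeneous polynomials in five commuting contractions.
\end{corollary}
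\begin{proof}
Let $T$ and $f$ be as in Theorem \ref{main theorem}, and let $N$ be the degree of $f$. The homogeneous polynomial $z_{5}^{N}f(z_{1}/z_{5},\ldots,z_{4}/z_{5})$ has the same supremum norm as $f$, and its value at $(T_{1},\ldots,T_{4},I)$ is $f(T)$.
\end{proof}

\section{Results for $C_{0}$-semigroups}\label{results for semigroups}

In this section we pass from contractions to generators. A slightly contracted Cayley transform gives exponential stability, and it keeps the norms of the generators under control.

\begin{proposition}\label{matrices}
Let $k\geq2$ and $N:=(24k^{4})^{k+1}$. Then there exist commuting operators $A_{1},\ldots,A_{4}$ on a finite-dimensional Hilbert space $X_{k}$ such that
\begin{align*}
\Real\langle A_{\nu}x,x\rangle\geq\norm{x}^{2}\qquad\text{and}\qquad\norm{A_{\nu}}\leq(2N+1)^{2}
\end{align*}
for all $x\in X_{k}$ and all $\nu$, and a rational function $r_{k}$, holomorphic on a neighborhood of $\overline{\C_{+}}{}^{4}$, such that
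\begin{align*}
\norm{r_{k}}_{\HT^{\infty}(\C_{+}^{4})}\leq1\qquad\text{and}\qquad\norm{r_{k}(A)}\geq\frac{\sqrt{k}}{82}.
\end{align*}
\end{proposition}
\begin{proof}
Take $T$ and $f$ from Theorem \ref{main theorem}. Let $\rho:=N/(N+1)$ and $\lambda:=(1+\rho)/(1-\rho)=2N+1$, and set
\begin{align*}
A_{\nu}:=\lambda(I-\rho T_{\nu})(I+\rho T_{\nu})^{-1}.
\end{align*}
Then $\norm{A_{\nu}}\leq\lambda^{2}$. For $x=(I+\rho T_{\nu})y$ one has $\norm{x}\leq(1+\rho)\norm{y}$, and hence
\begin{align*}
\Real\langle A_{\nu}x,x\rangle=\lambda\big(\norm{y}^{2}-\rho^{2}\norm{T_{\nu}y}^{2}\big)\geq\lambda\frac{1-\rho^{2}}{(1+\rho)^{2}}\norm{x}^{2}=\norm{x}^{2}.
\end{align*}
Moreover, $(\lambda-A_{\nu})(\lambda+A_{\nu})^{-1}=\rho T_{\nu}$. Define
\begin{align*}
r_{k}(z):=\frac{1}{e}f\Big(\frac{1}{\rho}\frac{\lambda-z_{1}}{\lambda+z_{1}},\ldots,\frac{1}{\rho}\frac{\lambda-z_{4}}{\lambda+z_{4}}\Big).
\end{align*}
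Then $r_{k}(A)=f(T)/e$, which has norm at least $\sqrt{k}/(30e)\geq\sqrt{k}/82$. For $w\in\overline{\mathbb{D}}{}^{4}$ the polynomial $\tau\mapsto\tau^{N}f(w/\tau)$ is bounded by one on $\T$, hence also at $\tau=\rho$. So $\abs{f(w/\rho)}\leq\rho^{-N}\leq e$, and $\abs{r_{k}}\leq1$ on $\C_{+}^{4}$.
\end{proof}

We can now prove Theorem \ref{semigroup result introduction}.

\begin{theorem}\label{semigroup theorem}
There exist generators $-A_{1},\ldots,-A_{4}$ of commuting $C_{0}$-semigroups on a separable Hilbert space $X$, with $\|e^{-tA_{\nu}}\|\leq e^{-t}$ for all $t\geq0$ and all $\nu$, and an $f\in\HT^{\infty}(\C_{+}^{4})$ such that the following holds. If $B$ is the closure of $A_{1}+\ldots+A_{4}$, then
\begin{align*}
D_{\log B}(\theta,1)\not\subseteq D(f(A))
\end{align*}
for each $\theta\in(0,\frac{1}{2})$. In particular, $f(A)$ is unbounded.
\end{theorem}
\begin{proof}
For $k\geq2$ let $A^{(k)}$ be the tuple on $X_{k}$ from Proposition \ref{matrices}. Set $X:=\bigoplus_{k}X_{k}$ and $A_{\nu}:=\bigoplus_{k}A_{\nu}^{(k)}$. Then $-A_{\nu}$ generates the $C_{0}$-semigroup $\bigoplus_{k}e^{-tA_{\nu}^{(k)}}$, which has norm at most $e^{-t}$, and these semigroups commute. Also $B=\bigoplus_{k}B_{k}$ and $\log B=\bigoplus_{k}\log B_{k}$, where $B_{k}:=\sum_{\nu}A_{\nu}^{(k)}$.

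The maps $f\mapsto k^{-1/2}(\log k)f(A^{(k)})$ are bounded on $\HT^{\infty}(\C_{+}^{4})$, and by Proposition \ref{matrices} their norms tend to infinity. So the uniform boundedness principle yields an $f\in\HT^{\infty}(\C_{+}^{4})$ with
\begin{align}\label{one function}
\sup_{k\geq2}\,\frac{\log k}{\sqrt{k}}\,\|f(A^{(k)})\|=\infty.
\end{align}

Next we estimate $\log B_{k}$. Let $K:=1+\norm{B_{k}}$. Since $\|(\tau+B_{k})^{-1}\|\leq(1+\tau)^{-1}$ for $\tau\geq0$, the integrand in
\begin{align*}
\log B_{k}=\int_{0}^{\infty}\Big(\frac{1}{1+\tau}-(\tau+B_{k})^{-1}\Big)\ud\tau=\int_{0}^{\infty}\frac{(B_{k}-I)(\tau+B_{k})^{-1}}{1+\tau}\,\ud\tau
\end{align*}
has norm at most $\min(2(1+\tau)^{-1},K(1+\tau)^{-2})$. Hence
\begin{align*}
\norm{\log B_{k}}\leq2\log K+1\leq Ck\log k
\end{align*}
for an absolute constant $C$, by the bound for $\|A_{\nu}^{(k)}\|$ in Proposition \ref{matrices}. The interpolation inequality now gives, for $x\in X_{k}$,
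\begin{align*}
\norm{x}_{D_{\log B}(\theta,1)}\leq C_{\theta}\norm{x}^{1-\theta}\norm{x}_{D(\log B)}^{\theta}\leq C_{\theta}'(k\log k)^{\theta}\norm{x}.
\end{align*}

Suppose that $D_{\log B}(\theta,1)\subseteq D(f(A))$ for some $\theta\in(0,\frac{1}{2})$. By the closed graph theorem $f(A)$ is then bounded from $D_{\log B}(\theta,1)$ to $X$. Hence $\|f(A^{(k)})\|=O((k\log k)^{\theta})$, which contradicts \eqref{one function}.
\end{proof}

\section{Rational approximation}\label{rational approximation}

A splitting method for the equation $u'+(A_{1}+\ldots+A_{d})u=0$ replaces the solution operator over one time step $\tau>0$ by $r(\tau A_{1},\ldots,\tau A_{d})$, for a rational function $r$. We call $r$ \emph{consistent} if
\begin{align*}
r(z)=e^{-(z_{1}+\ldots+z_{d})}+O(\abs{z}^{2})\qquad(z\to0),
\end{align*}
and \emph{$\mathcal{A}$-stable} if $r$ is holomorphic on $\C_{+}^{d}$ with $\abs{r}\leq1$. For $d\leq2$, the theorems of von Neumann and And\^{o} show that an $\mathcal{A}$-stable method is contractive whenever it is applied to commuting matrices that generate exponentially stable contraction semigroups. For four factors, $\mathcal{A}$-stability and consistency imply no bound at all, even for a single step.

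\begin{corollary}\label{schemes}
For each $K>0$ there exist a consistent $\mathcal{A}$-stable rational function $r$ in four variables, and commuting matrices $A_{1},\ldots,A_{4}$ with $\|e^{-tA_{\nu}}\|\leq e^{-t}$ for all $t\geq0$ and all $\nu$, such that $\norm{r(A)}\geq K$.
\end{corollary}
\begin{proof}
Let $A$ and $r_{k}$ be as in Proposition \ref{matrices}. We perturb the implicit Euler method $r_{0}(z):=\prod_{\nu}(1+z_{\nu})^{-1}$ by setting
\begin{align*}
r(z):=r_{0}(z)+\frac{1}{2}\Big(\frac{z_{1}}{1+z_{1}}\Big)^{2}r_{k}(z).
\end{align*}
Then $r$ is consistent. It is $\mathcal{A}$-stable because, for $z\in\C_{+}^{4}$,
\begin{align*}
1-\abs{r_{0}(z)}\geq1-\frac{1}{\abs{1+z_{1}}}\geq\frac{1}{2}\Big(1-\frac{1}{\abs{1+z_{1}}^{2}}\Big)\geq\frac{1}{2}\frac{\abs{z_{1}}^{2}}{\abs{1+z_{1}}^{2}}.
\end{align*}
Finally, $r_{k}(A)=2(I+A_{1}^{-1})^{2}(r(A)-r_{0}(A))$, where $\|A_{1}^{-1}\|\leq1$ and $\norm{r_{0}(A)}\leq1$. Hence $\sqrt{k}/82\leq8(\norm{r(A)}+1)$, and it suffices to take $k$ large.
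\end{proof}

\end{document}
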